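# Quasi-isometric classification of coherent right-angled Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Behrstock, Januszkiewicz and Neumann classified the right-angled Artin groups defined by $n$-trees up to quasi-isometry. We extend the classification to all chordal graphs, that is, to all coherent right-angled Artin groups. The complete invariant is a computable finite graph. This gives an algorithm deciding whether an arbitrary right-angled Artin group is quasi-isometric to a given coherent one. We also prove a conjecture of Casals-Ruiz for these groups.

## 1. Introduction

Graphs are simple and nonempty. For a finite graph $\Gamma$, let $A_\Gamma$ be the right-angled Artin group (RAAG) it defines. The graph is *chordal* if it has no induced cycle of length at least four. By Droms [D], this holds exactly when $A_\Gamma$ is coherent.

### Previous results

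- Behrstock and Neumann [BN] classified RAAGs defined by trees up to quasi-isometry.
- Behrstock, Januszkiewicz and Neumann [BJN] classified those defined by $n$-trees, using bisimilarity of coloured trees. An $n$-tree is built by gluing $(n+1)$-cliques along $n$-cliques in a tree pattern.
- Margolis [M] studied RAAGs through their JSJ decompositions over $\mathbb Z$. He obtained a classification and an algorithm when the rigid vertex groups are free abelian or have finite outer automorphism group. This covers the connected chordal graphs whose biconnected components are complete. The method gives no reduction for a graph without cut vertices.
- The theorems on free products [PW] and direct products [KKL] handle chordal graphs with no induced four-vertex path; see [C, §2].
- Bestvina, Kleiner and Sageev [BKS] and Huang [H1, H2] classified several rigid families: atomic, finite Out, weak type I and type II. These contain no nonabelian coherent RAAG.
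- Bensaid, Genevois and Tessera [BGT] recently proved that splitting over an abelian subgroup is a quasi-isometry invariant among RAAGs.

In a general chordal graph, cliques of different sizes are glued along faces of any codimension, and these faces may overlap or be nested. We treat this general case.

### New results

Cliques are sets of vertices and may be empty. The *link* $\operatorname{lk}K$ of a clique $K$ is the subgraph induced on the vertices outside $K$ that are adjacent to all of $K$. A *separator* is a clique whose link has at least two components. Thus $\emptyset$ is a separator exactly when the graph is disconnected.

**Definition 1.1.** A *bisimulation* from $\Gamma$ to $\Lambda$ is a nonempty set $\mathcal R$ of bijections from maximal cliques of $\Gamma$ to maximal cliques of $\Lambda$ such that every $f\colon C\to C'$ in $\mathcal R$ satisfies the following.

- **(B1)** A subset $S\subseteq C$ is a separator if and only if $f(S)$ is.
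- **(B2)** If $S\subseteq C$ is a separator, every maximal clique containing $S$ is the domain of a member of $\mathcal R$ extending $f|_S$.
- **(B3)** If $S\subseteq C$ is a separator, every maximal clique containing $f(S)$ is the range of a member of $\mathcal R$ extending $f|_S$.

The graphs are *bisimilar* if a bisimulation exists.

For a finite chordal graph $\Gamma$, form $\Gamma^+$ by adding, for each separator $S$, a new vertex $z_S$ with link $S$.

A *pruning* of a finite chordal graph $\Delta$ is the following operation. Let $S$ be a separator whose link has at least three components, and let $\Sigma$ be a component of $\Delta-S$. Suppose that some bisimulation from $\Delta$ to itself contains a map $f\colon C\to C'$ with
$$S\subseteq C,\qquad f|_S=\mathrm{id},\qquad C\cap\Sigma\neq\emptyset,\qquad C'\cap\Sigma=\emptyset .$$
Then delete $\Sigma$. Let $\Gamma^\flat$ be the result of pruning $\Gamma^+$ until no pruning is possible.

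Finally, the *extension graph* $\Gamma^e$ [KK] has as vertices the conjugates in $A_\Gamma$ of the standard generators. Two of them are adjacent when they commute.

**Theorem A.** *Let $\Gamma$ be a finite chordal graph. Up to isomorphism, $\Gamma^\flat$ is independent of the choices made. For any finite graph $\Lambda$, the following are equivalent.*

1. *$A_\Gamma$ and $A_\Lambda$ are quasi-isometric.*
2. *$\Lambda$ is chordal, and $\Gamma^+$ and $\Lambda^+$ are bisimilar.*
3. *$\Lambda$ is chordal, and $(\Gamma^+)^e\cong(\Lambda^+)^e$.*
4. *$\Lambda$ is chordal, and $\Gamma^\flat\cong\Lambda^\flat$.*

*These conditions can be decided in time polynomial in the number of vertices and in $d!$, where $d$ is the largest size of a clique of $\Gamma$.*

Casals-Ruiz [C, Conjecture 1] conjectured the following for all finite graphs, and proved it for $n$-trees and some other classes.

**Corollary B.** *If $\Gamma$ is chordal and $A_\Lambda$ is quasi-isometric to $A_\Gamma$, then $\Lambda$ is an induced subgraph of $\Gamma^e$ and $\Gamma$ is an induced subgraph of $\Lambda^e$. In particular, each group embeds in the other.*

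For an $n$-tree, the separators are the spines of the pieces of [BJN]. A bijection between maximal cliques is then a permutation of the $n+1$ colours, and (B2) and (B3) propagate this permutation. This accounts for the single permutation of colours in their theorem.

Here is an example of a different kind. Let $\mathcal H$ be any family of subsets of an $n$-element set, each of size at most $n-2$. Take the complete graph on that set, and add a positive number of vertices with link $S$ for each $S\in\mathcal H$. The separators are the members of $\mathcal H$, and there is only one $n$-clique. By condition (2), two such graphs define quasi-isometric groups exactly when the hypergraphs are isomorphic.

### Method

We build quasi-isometries by downward induction on the size of separators. Each step uses a tree of cylinders, as in [GL], and a version of the Papasoglu–Whyte argument [PW] that does not worsen the constants on the parts being glued. Related gluings along cut vertices appear in [BN] and [M]. The use of bisimilarity comes from [BN, BJN], and Definition 1.1 is modelled on guarded bisimulation in logic [ANB]. For the converse, the one substantial outside input is Huang's theorem on stable cliques, stated as Theorem 5.1.

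## 2. Clique trees and matchings

In this section graphs may be infinite. A *clique tree* for a graph $\Delta$ is a tree $T$ with sets $C_t\subseteq V(\Delta)$ of bounded size, one for each vertex $t$, such that:

- for each vertex $v$ of $\Delta$, the set $\{t:v\in C_t\}$ spans a nonempty subtree;
- two distinct vertices of $\Delta$ are adjacent exactly when they lie in a common $C_t$;
- for each edge $e=tu$, the set $S_e=C_t\cap C_u$ is a proper subset of both $C_t$ and $C_u$.

A finite graph has a clique tree if and only if it is chordal [G]. By the Helly property for subtrees, the set $T_K=\{t:K\subseteq C_t\}$ spans a nonempty subtree for each clique $K$. The $C_t$ are therefore the maximal cliques, each listed once.

Each vertex outside $S_e$ occurs on only one side of $e$, and adjacent such vertices occur on the same side. So **each component of $\Delta-S_e$ occurs on only one side of $e$**.

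**Lemma 2.1.** *The separators are exactly the sets $S_e$. For a separator $S$, the components of $\operatorname{lk}S$ correspond to the components left when the edges with $S_e=S$ are deleted from $T_S$. Distinct components of $\operatorname{lk}S$ lie in distinct components of $\Delta-S$.*

*Proof.* A maximal clique is neither a separator nor an $S_e$. For any other clique $S$, the link is the union of the nonempty cliques $C_t\setminus S$ with $t\in T_S$. The two cliques at the ends of an edge with $S_e\neq S$ intersect. Two cliques on opposite sides of an edge with $S_e=S$ lie in different components of $\Delta-S$. ∎

Call a graph *saturated* if every separator is the link of a vertex. If $\Gamma$ is finite and chordal, attach to its clique tree one leaf $S\cup\{z_S\}$ for each separator $S$. This gives a clique tree for $\Gamma^+$. So $\Gamma^+$ is chordal and saturated, and has the same separators as $\Gamma$.

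Consider a bisimulation between graphs with clique trees. Walking along the trees and using (B2) and (B3), we see that every maximal clique of the first graph is a domain and every maximal clique of the second is a range. Hence composites of bisimulations are bisimulations. So are inverses and unions. In particular, bisimilarity is an equivalence relation.

Fix two graphs $\Delta,\Delta'$ with clique trees. Let $\mathcal R$ be the union of all bisimulations from either graph to either graph. It is closed under composition and inversion, and it contains the restrictions of automorphisms to maximal cliques.

For a subtree $B$ of either clique tree, put $V_B=\bigcup_{t\in B}C_t$. We say that $B$ *contains* a clique $S$ if $B$ meets $T_S$. A *matching* $\varphi\colon B\to B'$ is a bijection $V_B\to V_{B'}$, together with a bijection $t\mapsto t'$ between the vertices of $B$ and $B'$, such that $\varphi$ restricts to a member $C_t\to C_{t'}$ of $\mathcal R$ for each $t$. A matching need not preserve the edges of the trees. A matching between whole clique trees is an isomorphism of the graphs.

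A *$k$-block* is a component of a clique tree after the edges with $|S_e|<k$ are deleted. The $0$-blocks are the whole trees. For large $k$, the $k$-blocks are single vertices. By Lemma 2.1, if $S$ is a separator of size $k$, the $(k+1)$-blocks containing $S$ correspond to the components of $\operatorname{lk}S$.

**Lemma 2.2 (gluing).** *Let $\mathcal M$ be a set of matchings between $(k+1)$-blocks with the following property.*

**(E)** *Let $\varphi_0\colon B_0\to B_0'$ be in $\mathcal M$, and let $S$ be a separator of size $k$ contained in $B_0$. Then there is a bijection $B\mapsto B'$ from the $(k+1)$-blocks containing $S$ to those containing $\varphi_0(S)$, and there are matchings $\varphi_B\colon B\to B'$ in $\mathcal M$ that agree with $\varphi_0$ on $S$, with $\varphi_{B_0}=\varphi_0$.*

*Then every member of $\mathcal M$ extends to a matching between $k$-blocks, obtained by applying (E) once at each separator of size $k$ in the domain. The same holds if matchings carry integer labels $(n_v)_{v\in V_B}$ and agreement on $S$ includes agreement of labels.*

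*Proof.* Let $U$ be a $k$-block. If $U$ contains a separator $S$ of size $k$, then $T_S\subseteq U$. Collapse each $(k+1)$-block of $U$ to a point. The images of these subtrees $T_S$ partition the edges of the resulting tree. Hence the bipartite incidence graph $\mathcal T(U)$ of the $(k+1)$-blocks and the size-$k$ separators in $U$ is a tree.

By (B1), a matching $B\to B'$ gives a bijection between the size-$k$ separators contained in $B$ and those contained in $B'$. Start from the given matching and apply (E), moving outwards in $\mathcal T(U)$. This produces an isomorphism $\mathcal T(U)\to\mathcal T(U')$ and matchings $\varphi_B$ that agree on each separator.

A vertex of $V_{B_1}\cap V_{B_2}$ lies in every separator on the path from $B_1$ to $B_2$ in $\mathcal T(U)$. So the maps $\varphi_B$, and their labels, agree on all overlaps. The same argument applies to their inverses. ∎

**Types.** Let $\sigma\colon S\to S'$ be the restriction of a member of $\mathcal R$ to a separator of size $k$. List the $(k+1)$-blocks containing $S$ and, separately, those containing $S'$. Identify $S$ with $S'$ by $\sigma$. Two listed blocks have the same *type* if some matching between them restricts to the identity of $S$ under this identification. This is an equivalence relation. The next lemma is immediate from (B2) and (B3).

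**Lemma 2.3.** *If every member of $\mathcal R$ extends to a matching between $(k+1)$-blocks, then the same types occur at $S$ and at $S'$.* ∎

## 3. Geometric models

Let $T$ be a clique tree for $\Delta$. A *tree of flats* over $T$ is a graph $X$ built as follows. For each $t$, take the standard grid $F_t=\{t\}\times\mathbb Z^{C_t}$. For each edge $e=tu$, choose $\alpha\in\mathbb Z^{C_t\setminus S_e}$ and $\beta\in\mathbb Z^{C_u\setminus S_e}$. For every $y\in\mathbb Z^{S_e}$, join $(t,(y,\alpha))$ to $(u,(y,\beta))$ by an edge, called a *rung*. We call $\Delta$ the *coordinate graph* of $X$.

For a subtree $B$, let $X_B$ be the subgraph induced on the flats $F_t$ with $t\in B$. It is isometrically embedded. Indeed, composing the maps $(u,(y,*))\mapsto(t,(y,\alpha))$ along edges directed towards $B$ gives a $1$-Lipschitz retraction onto $X_B$.

A matching $\varphi\colon B\to B'$ with integer labels $(n_v)$ defines a bijection between the vertices of $X_B$ and $X'_{B'}$:
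$$(t,x)\mapsto(t',x'),\qquad x'_{\varphi(v)}=x_v+n_v .$$
We call this a *flat map*. A *symmetry* is a flat map $X\to X$ that is a graph automorphism. Symmetries act on $T$ and permute its $k$-blocks. We call $X$ *cocompact* if it has bounded degree and its symmetries have finitely many orbits of vertices.

**Proposition 3.1.** *Let $\Gamma$ be finite and chordal, and let $G$ be $A_\Gamma$ or $A_{\Gamma^+}$. Then $G$ is quasi-isometric to a cocompact tree of flats whose coordinate graph is bisimilar to $\Gamma$. For $G=A_\Gamma$, the coordinate graph is $\Gamma^e$.*

*Proof.* Let $T_0$ be a clique tree for $\Gamma$. Give it vertex groups $A_C$ and edge groups $A_{S_e}$. The fundamental group of this graph of groups is $A_\Gamma$. To obtain $A_{\Gamma^+}$, choose a maximal clique $C(S)\supseteq S$ for each separator $S$. Add a loop there with edge group $A_S$, the natural inclusion at both ends, and stable letter $z_S$. In either case let $T$ be the Bass–Serre tree.

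Let $V$ be the set of $G$-conjugates of vertices of $\Gamma$, and let $\Delta$ be the commutation graph on $V$. Abelianisation shows that each $v\in V$ is conjugate to a unique vertex $\lambda(v)$ of $\Gamma$. It also shows that $V\cap gA_Kg^{-1}=gKg^{-1}$ for every clique $K$ of $\Gamma$.

Thus the elements of $V$ fixing the vertex $t=gA_C$ form the set $C_t=gCg^{-1}$, and those fixing an edge $gA_S$ form $gSg^{-1}$. Fixed sets are subtrees, and two commuting elliptic elements have a common fixed vertex. So $T$ is a clique tree for $\Delta$. The maximal cliques and separators of $\Delta$ are the conjugates of those of $\Gamma$. It follows that the maps $\lambda|_{C_t}$ form a bisimulation from $\Delta$ to $\Gamma$.

Let $X$ have vertices $(g,C)$, where $g\in G$ and $C$ is a maximal clique of $\Gamma$. Join:

- $(g,C)$ to $(gv,C)$ for $v\in C$;
- $(g,C)$ to $(g,D)$ for each edge $CD$ of $T_0$;
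- $(g,C(S))$ to $(gz_S,C(S))$, when $G=A_{\Gamma^+}$.

The graph $X$ is connected, and $G$ acts on it freely with finite quotient. So $(g,C)\mapsto g$ is a quasi-isometry.

For $t=gA_C$, the free abelian group with basis $C_t$ acts simply transitively on $F_t=gA_C\times\{C\}$. For an edge $e=tu$, the edges from $F_t$ to $F_u$ pair two $\langle S_e\rangle$-orbits equivariantly. Choose origins in the flats, moving outwards in $T$, so that these edges preserve the $S_e$-coordinates. This makes $X$ a tree of flats.

An element of $G$ takes the coordinate $v$ to its conjugate, with a shift that is constant on each flat. The shift is unchanged across rungs, so it depends only on $v$. Hence $G$ acts by symmetries. ∎

We will also use that, for cliques $K_1,K_2$ of $\Gamma^e$,
$$\langle K_1\rangle\cap\langle K_2\rangle=\langle K_1\cap K_2\rangle. \tag{3.1}$$
To see this, let $K_1\subseteq C_t$ and $K_2\subseteq C_u$. An element of the left side fixes the path from $t$ to $u$, so it lies in $\langle S_e\rangle$ for each edge $e$ of that path. Its expression in the basis $C_s$ is therefore the same at every vertex $s$ of the path, and so involves only $K_1\cap K_2$.

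## 4. Constructing quasi-isometries

**Theorem 4.1.** *Let $X,X'$ be cocompact trees of flats with bisimilar coordinate graphs. Then there is a bi-Lipschitz flat map $X\to X'$. In particular, the coordinate graphs are isomorphic.*

We prove the following statement by downward induction on $k$. The flats and blocks in it may belong to either space, and we write $X_B$ in both cases.

**P($k$).** *There is $L_k$ such that every flat map between two single flats extends to an $L_k$-bi-Lipschitz flat map between the parts lying over their $k$-blocks.*

For large $k$ this holds with $L_k=1$, and P(0) implies the theorem.

Assume P($k+1$) and put $L=L_{k+1}$. In this section, *bounded* means bounded in terms of $X$, $X'$ and $L$ only.

**Lemma 4.2.** *The $L$-bi-Lipschitz flat maps between $(k+1)$-blocks, viewed as labelled matchings, satisfy (E). Moreover, the maps in (E) can be chosen so that the bijection $X_{T_S}\to X_{T_{S'}}$ they induce, where $S'=\varphi_0(S)$, has bounded bi-Lipschitz constant.*

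This lemma implies P($k$). Extend the given map by P($k+1$), and then by Lemma 2.2, to a flat map $X_U\to X_{U'}$ between $k$-blocks. Every edge of $X_U$ lies over a $(k+1)$-block, or in some $X_{T_S}$ with $S$ a separator of size $k$. So its endpoints are sent a bounded distance apart. The same holds for the inverse.

*Proof of Lemma 4.2.* Let $\Phi_0\colon X_{B_0}\to X_{B_0'}$ be the given flat map, and let $\sigma\colon S\to S'$ be the restriction of its matching. Separating off the coordinates in $S$ and $S'$ gives product decompositions of graphs
$$X_{T_S}=\mathbb Z^S\times Y,\qquad X_{T_{S'}}=\mathbb Z^{S'}\times Y'.$$

Each $(k+1)$-block $B$ containing $S$ gives a connected subgraph $P\subseteq Y$ with $X_{B\cap T_S}=\mathbb Z^S\times P$. We call $P$ a *piece* and give it the type of $B$. Pieces are infinite, because $S$ is not a maximal clique. Each edge $e$ with $S_e=S$ gives a single edge of $Y$, called a *bridge*. The bridges join the pieces in a tree pattern, and there is at least one bridge. The same description applies to $Y'$. By Lemma 2.3, the same types occur in $Y$ and $Y'$.

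An $L$-bi-Lipschitz flat map $X_B\to X_{B'}$ that agrees with $\Phi_0$ on $S$, labels included, induces an $L$-bi-Lipschitz bijection $P\to P'$. Call such bijections *admissible*. In particular, $\Phi_0$ induces an admissible map $P_0\to P_0'$. It suffices to extend this map to a bijection $\theta\colon Y\to Y'$ that is admissible on every piece and has bounded bi-Lipschitz constant.

**Step 1: density.** Consider pairs consisting of a point of a flat $F_t$ and a sequence of distinct elements of $C_t$. Let $\rho$ bound the number of orbits of such pairs under symmetries, in each of the two spaces.

Let $H$ be the group of symmetries whose matching fixes $S$ pointwise. It acts on $Y$, preserves types, and has at most $\rho$ orbits of vertices. So there are at most $\rho$ types, and the stabiliser $H_P$ of a piece $P$ has at most $\rho$ orbits on $P$. By connectedness, each $H$-orbit is $\rho$-dense in $Y$, and each $H_P$-orbit in $P$ is $\rho$-dense in $P$. The same holds for the corresponding group $H'$ acting on $Y'$. We draw three consequences, each valid with $Y$ and $Y'$ interchanged.

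**(a)** *If $P$ has a neighbouring piece of type $\tau$, then the endpoints in $P$ of bridges to pieces of type $\tau$ are $\rho$-dense in $P$.*

Indeed, translate one such bridge by $H_P$.

**(b)** *If $P\subseteq Y$ and $P'\subseteq Y'$ have the same type, $y\in P$ and $y'\in P'$, then some admissible map $P\to P'$ sends $y$ within $\rho$ of $y'$.*

Let $y$ come from the flat $F_t$. As the types agree, there is $f\colon C_t\to C_u$ in $\mathcal R$ extending $\sigma$, with $u$ in the block of $P'$. After composing with an element of $H'_{P'}$, we may assume that the image of $F_u$ in $P'$ has a point $y''$ within $\rho$ of $y'$. Give the vertices of $S$ the labels of $\Phi_0$. Choose the labels on $C_t\setminus S$ so that $y\mapsto y''$. Now extend by P($k+1$).

**(c)** *Let $y\in P$ be an endpoint of a bridge $e$. For each type $\tau$ there is a path from $y$, of length at most $3\rho+1$ and not crossing $e$, that ends in a piece having a neighbour of type $\tau$.*

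Some piece has a neighbour of type $\tau$. So a geodesic $\gamma$ of length at most $\rho$ runs from $y$ to such a piece. If $\gamma$ crosses $e$, then $e$ is its first edge. In that case choose $g\in H_P$ with $0<d(y,gy)\le2\rho+1$, which is possible because $P$ is infinite. Go from $y$ to $gy$ inside $P$, and then follow $g\gamma$. The geodesic $g\gamma$ leaves $P$ at once by the bridge $ge\neq e$ and does not return. This proves (c).

Choose one such path for each type, and let $\mathcal A(e,y)$ be the set of pieces these paths meet. It has at most $a=\rho(3\rho+2)$ members.

**Step 2: packets.** Let $\theta\colon P\to P'$ be admissible. Give each bridge at $P'$ its endpoint in $P'$ as its *position*. Give each bridge at $P$ the $\theta$-image of its endpoint in $P$. A *packet* is a pair $(E,E')$ of nonempty sets of bridges at $P$ and $P'$ respectively. Its *size* is $|E|+|E'|$, and its *width* is the diameter of its set of positions.

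**(d)** *There is a bounded number $M$ with the following property. For every $n$ there is $W(n)$, depending only on $n$, $X$, $X'$ and $L$, such that after at most $n$ bridges are discarded, the remaining bridges at $P$ and $P'$ can be partitioned into packets of size at most $M$ and width at most $W(n)$.*

It is essential that $M$ does not depend on $n$. By (a), the positions of each of the two families of bridges are $r$-dense in $P'$, where $r=L\rho$. Choose a maximal set of points of $P'$ at mutual distances greater than $2r$, and assign each vertex to a nearest one. Each resulting cell contains the $r$-ball about its centre and lies in the $2r$-ball. So each cell defines a packet. These packets have bounded size, say at most $M-1$.

Discarding bridges damages at most $n$ of these packets. Dissolve the damaged packets. Give each of their surviving bridges, of which there are at most $nM$, to a different undamaged packet. The graph $P'$ is infinite and connected, and cells have bounded cardinality. So every point has $n+nM$ cells within a distance controlled by $n$, and the receiving packets can be chosen within that distance. This proves (d).

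Fix $n=2aM$ and $W=W(n)$. Both are bounded.

**Step 3: construction of $\theta$.** Root the two trees of pieces at $P_0$ and $P_0'$. Every other piece has an *entry bridge*, leading towards the root. Its endpoint in the piece is the *entry point*.

We proceed in rounds. After each round, $\theta$ is a bijection between connected unions of pieces, admissible on each piece. The bridges leaving these two unions are partitioned into packets of size at most $M$ and width at most $W$. To start, apply (d) to $P_0\to P_0'$.

In a round, we treat every current packet $(E,E')$ as follows. Let $Q\to Q'$ be the pair of pieces to which it belongs. Fix an endpoint $o\in Q$ of a bridge of $E$ and an endpoint $o'\in Q'$ of a bridge of $E'$.

Let $\mathcal A$ be the union of the sets $\mathcal A(e,y)$, where $e\in E$ and $y$ is the endpoint of $e$ outside $Q$. Define $\mathcal A'$ from $E'$ in the same way. Then $|\mathcal A|+|\mathcal A'|\le aM$.

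For each type $\tau$, enlarge whichever family has fewer pieces of type $\tau$ until the numbers are equal. This is possible by (c): that family has a member with a neighbour of type $\tau$. By (a), and since pieces are infinite, this member has enough unused neighbours of type $\tau$ within bounded distance of its entry point.

The two families now have the same number of pieces of each type, and at most $aM$ pieces each. Moreover:

> (∗) The entry points of the members of $\mathcal A$ are at bounded distance from $o$. Those of the members of $\mathcal A'$ are at bounded distance from $o'$.

Pair the members of $\mathcal A$ and $\mathcal A'$ by type. On each pair $(P,P')$, use (b) to define $\theta$ as an admissible map sending the entry point of $P$ within $\rho$ of the entry point of $P'$. Among the bridges at $P$ and $P'$, discard the entry bridges of members of $\mathcal A$ and $\mathcal A'$. There are at most $n$ of these. Partition the rest into packets by (d).

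Different packets involve disjoint branches, so these choices do not conflict. Each round absorbs every piece adjacent to the previous unions. In the limit, $\theta$ is a bijection $Y\to Y'$ that is admissible on each piece.

**Step 4: the bound.** The map $\theta$ is $L$-Lipschitz on each piece. Every bridge of $Y$ is the entry bridge of a member of some family $\mathcal A$ from Step 3. Let $z$ be an endpoint of that bridge. By (∗), $d(z,o)$ is bounded.

If $z\in Q$, the bridge belongs to $E$, so $d(\theta z,o')\le W$. Otherwise $z$ lies in a member of $\mathcal A$, at bounded distance from its entry point. Then $\theta z$ is at bounded distance from the entry point of the paired piece, and hence from $o'$ by (∗).

So the two endpoints of each bridge have images a bounded distance apart. The same argument applies to $\theta^{-1}$. This proves Lemma 4.2, and with it Theorem 4.1. ∎

Proposition 3.1 and Theorem 4.1 give the following.

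**Corollary 4.3.** *Let $\Gamma,\Lambda$ be finite chordal graphs. Then $A_\Gamma$ is quasi-isometric to $A_{\Gamma^+}$. If $\Gamma$ and $\Lambda$ are bisimilar, then $A_\Gamma$ and $A_\Lambda$ are quasi-isometric, and $\Gamma^e\cong\Lambda^e$.* ∎

## 5. Invariance under quasi-isometries

A *standard flat* in a RAAG is a coset $gA_K$ with $K$ a clique. A clique $K$ of $\Gamma$ is *stable* if every quasi-isometry from $A_\Gamma$ to a RAAG sends each coset $gA_K$ within uniformly bounded Hausdorff distance of a coset of a standard subgroup. The bound may depend only on the graphs and the quasi-isometry constants. The target coset is quasi-isometric to $\mathbb Z^{|K|}$, so it is a standard flat. The empty clique is stable.

Write $\operatorname{st}v=\{v\}\cup\operatorname{lk}v$. We use the "if" direction of the following characterisation.

**Theorem 5.1** (Huang [H1, Section 3]). *A clique $K$ of a finite graph is stable if and only if there are no vertices $w\in K$ and $v\notin K$ with $\operatorname{lk}w\subseteq\operatorname{st}v$.*

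Call a maximal clique $C$ *loose* if the union of the separators contained in $C$ is itself a separator and has $|C|-1$ elements. This separator is the *core* of $C$. A bijection satisfying (B1) preserves looseness and cores. If a separator $S$ is the link of a vertex $z$, then no separator contains $z$, so $S\cup\{z\}$ is loose with core $S$.

**Lemma 5.2.** *In a finite chordal graph, all separators and all maximal cliques that are not loose are stable.*

*Proof.* Suppose $w\in K$, $v\notin K$ and $\operatorname{lk}w\subseteq\operatorname{st}v$.

If $v$ is adjacent to $w$, then $v$ lies in $\operatorname{lk}K$ and is adjacent to all its other vertices. So $K$ is neither maximal nor a separator.

If $v$ is not adjacent to $w$, then $S=\operatorname{lk}w$ is a clique, because there is no induced square. So $\operatorname{lk}K\subseteq S$ is complete, and $K$ is not a separator. The graph $\operatorname{lk}S$ contains $v$ and the isolated vertex $w$, so $S$ is a separator. If $K$ is maximal, then $K=S\cup\{w\}$, which is loose. ∎

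The next proposition is closely related to the coarse separation results of [BGT]. We give a direct proof.

**Proposition 5.3.** *If $\Gamma$ is chordal and $A_\Lambda$ is quasi-isometric to $A_\Gamma$, then $\Lambda$ is chordal.*

*Proof.* Suppose $\Omega\subseteq\Lambda$ is an induced cycle of length at least four, and put $Z=A_\Omega$. Killing the other generators gives a $1$-Lipschitz retraction $\pi\colon A_\Lambda\to Z$ that takes standard flats to standard flats.

*Claim.* In the Cayley graph of $Z$, the complement of the $R$-neighbourhood $N$ of any standard flat is connected, for every $R$.

We may take the flat to be $A_K$. The graph $J=\Omega-K$ is connected and has an edge. The exponent sums of the letters of $J$ are bounded on $N$. So for adjacent $a,b\in J$, each plane $g\langle a,b\rangle$ meets $N$ in a finite set. Consequently the ends of all the lines $g\langle a\rangle$, for $a\in J$, lie in one component $c(g)$ of $Z\setminus N$.

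Each generator $s$ commutes with some $a\in J$, because the star of $s$ in $\Omega$ is not a clique. Then $ga^m$ and $gsa^m$ are adjacent for all $m$, so $c(g)=c(gs)$. Thus $c$ is constant.

Distance to $A_K$ counts separating hyperplanes in the universal cover of the Salvetti complex. No hyperplane labelled by $a\in J$ crosses $A_K$. Hence $d(ga^m,A_K)$ has the form $|m-m_0|+\text{const}$. Every $g\notin N$ is therefore joined to $c(g)$ by a ray outside $N$. This proves the claim.

Let $X$ be the tree of flats for $A_\Gamma$ from Proposition 3.1, with tree $T$ and flats of dimension at most $d$. Let $p\colon Z\to X$ be the restriction of a quasi-isometry $A_\Lambda\to X$.

Each edge $e$ of $T$ divides $X$ into two sides. If $p$ sends two adjacent elements of $Z$ to different sides, it sends them uniformly close to the rungs of $e$. These rungs correspond to a coset of $A_S$ for a separator $S$. By Lemma 5.2, all such elements lie uniformly close to one standard flat of $A_\Lambda$. Applying $\pi$, they lie in the $R$-neighbourhood $N_e$ of a standard flat of $Z$, with $R$ independent of $e$. By the claim, $p(Z\setminus N_e)$ lies on one side of $e$.

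Let $Z_r$ be the $r$-ball about the identity in $Z$. It grows exponentially, while $|Z_r\cap N_e|=O(r^2)$ uniformly in $e$. Weight the vertices of $T$ by the number of elements of $Z_r$ sent to their flats. Choose a vertex $t$ such that each component of $T-t$ carries at most half the weight.

For an edge $e$ at $t$, the side containing $t$ carries at least half the weight. For large $r$ it must therefore be the side containing $p(Z\setminus N_e)$. So each component of $T-t$ has weight $O(r^2)$.

The set $p(Z_r)$ lies in a ball of $X$ of radius $O(r)$. This ball meets $F_t$ in $O(r^d)$ points. It is connected and does not lie over a single component of $T-t$. So every component it meets is attached by a rung at one of those points, and only $O(r^d)$ components have positive weight. The vertex $t$ itself has weight $O(r^d)$. Hence $|Z_r|=O(r^{d+2})$, a contradiction. ∎

From now on both graphs are chordal. The coarse intersection of two subgroups of a finitely generated group is their intersection [MSW, Lemma 2.2]. By (3.1), distinct cliques of an extension graph therefore generate subgroups at infinite Hausdorff distance. Note also that $gA_K$ is at finite Hausdorff distance from $\langle gKg^{-1}\rangle$.

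**Lemma 5.4.** *Let $q\colon A_\Gamma\to A_\Lambda$ be a quasi-isometry and let $K$ be a stable clique. Suppose $q(gA_K)$ is at finite Hausdorff distance from $g'A_{K'}$. Then $A_{\operatorname{lk}K}$ and $A_{\operatorname{lk}K'}$ are quasi-isometric. In particular, $K$ is maximal if and only if $K'$ is, and $K$ is a separator if and only if $K'$ is.*

*Proof.* Translate so that $g=g'=1$, and let $\bar q$ be a quasi-inverse. The maps $x\mapsto\bar q(h\,q(x))$, for $h\in A_\Lambda$, are quasi-isometries with uniform constants. By stability of $K$, the map $\bar q$ therefore sends all cosets $hA_{K'}$ uniformly close to standard flats.

Suppose a standard flat $xA_J$ is at finite Hausdorff distance from $A_K$. Then $xJx^{-1}=K$. So $J=K$ and $x$ centralises $K$, which means that $x\in A_K\times A_{\operatorname{lk}K}$ [S]. Thus these flats are the cosets $xA_K$ with $x\in A_{\operatorname{lk}K}$. Under Hausdorff distance they form a space isometric to $A_{\operatorname{lk}K}$. The same holds for $K'$, and $q,\bar q$ induce mutually inverse quasi-isometries between these two spaces.

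Finally, $A_{\operatorname{lk}K}$ is trivial exactly when $K$ is maximal, and it has infinitely many ends exactly when $K$ is a separator. ∎

**Proposition 5.5.** *If $\Gamma,\Lambda$ are saturated finite chordal graphs and $A_\Gamma$ is quasi-isometric to $A_\Lambda$, then $\Gamma$ and $\Lambda$ are bisimilar.*

*Proof.* Let $q$ be a quasi-isometry. By Proposition 3.1, it suffices to find a bisimulation from $\Gamma^e$ to $\Lambda^e$.

Call a clique $K$ of $\Gamma^e$ *preserved* if $q(\langle K\rangle)$ is at finite Hausdorff distance from $\langle K^*\rangle$ for some clique $K^*$ of $\Lambda^e$. Define preserved cliques of $\Lambda^e$ using a quasi-inverse. Then $K\mapsto K^*$ is a bijection between the preserved cliques, and $|K|=|K^*|$. Quasi-isometries respect coarse intersections. So by (3.1), preserved cliques are closed under intersection, and $(K_1\cap K_2)^*=K_1^*\cap K_2^*$. In particular, $*$ and its inverse preserve inclusions.

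For a preserved clique $K$ in either graph, let $K^\circ$ be the set of vertices for which $K$ is the smallest preserved clique containing them. Then $K$ is the disjoint union of the sets $J^\circ$ over the preserved $J\subseteq K$. Induction on $|K|$ gives $|K^\circ|=|(K^*)^\circ|$. Choose bijections $K^\circ\to(K^*)^\circ$. Together they define an injective map $\psi$ on the union of the preserved cliques, with $\psi(K)=K^*$ for every preserved $K$.

Apply Lemmas 5.2 and 5.4 in both directions. They show that $*$ restricts to a bijection between the separators. They also show that a non-loose maximal clique $C$ is preserved, and that $C^*$ is maximal. The map $\psi|_C$ satisfies (B1), so $C^*$ is not loose. By symmetry, $*$ is a bijection between the non-loose maximal cliques.

Take the following set of maps:

- $\psi|_C$, for each non-loose maximal clique $C$;
- for each loose $C$ with core $S$ and each loose $C'$ with core $S^*$, the unique bijection $C\to C'$ extending $\psi|_S$.

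Each of these satisfies (B1) and agrees with $\psi$ on every separator in its domain. By saturation, every separator of either extension graph is the core of a loose clique. Hence every maximal clique of $\Gamma^e$ occurs as a domain, and every maximal clique of $\Lambda^e$ occurs as a range. This gives (B2) and (B3). ∎

## 6. The normal form

**Lemma 6.1.** *Pruning a saturated finite chordal graph $\Delta$ gives a saturated chordal graph bisimilar to $\Delta$.*

*Proof.* Let $S$, $\Sigma$ and $f\colon C\to C'$ be as in the definition of pruning, and put $\Delta_1=\Delta-\Sigma$. As an induced subgraph, $\Delta_1$ is chordal. Call a clique *kept* if it misses $\Sigma$. Any other clique lies in $S\cup\Sigma$. Since $S\subsetneq C'$ and $C'$ is kept, the maximal cliques of $\Delta_1$ are the kept maximal cliques of $\Delta$.

We first show that a kept clique $J$ is a separator of $\Delta_1$ exactly when it is a separator of $\Delta$, and that it is then the link of a vertex of $\Delta_1$.

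*Case $J\not\subseteq S$.* The link of $J$ misses $\Sigma$, so nothing changes.

*Case $J\subsetneq S$.* A path in $\operatorname{lk}J$ can enter or leave $\Sigma$ only through the clique $S\setminus J$. So a connected link stays connected. If $J$ is a separator of $\Delta$, let $z$ be a vertex with link $J$. Then $z\notin S$, because vertices of $S$ have neighbours outside $S$. So $\{z\}$ is a component of $\Delta-S$. It is not $\Sigma$, which contains a vertex adjacent to all of $S$. Thus the link of $J$ in $\Delta_1$ contains both the isolated vertex $z$ and $S\setminus J$.

*Case $J=S$.* By Lemma 2.1, exactly one component of $\operatorname{lk}S$ is deleted, so at least two remain. Let $z$ have link $S$. If $z$ is deleted, then $\Sigma=\{z\}$ and $C=S\cup\{z\}$. By (B1), $f(z)$ lies in no separator contained in $C'$. The clique tree then shows that $C'$ is the only maximal clique containing $f(z)$. So $f(z)$ is a surviving vertex with link $S$.

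Now let $\mathcal R$ be the union of all bisimulations from $\Delta$ to itself.

*Claim.* If $J$ is a kept separator and $D\supseteq J$ is a maximal clique, then some member of $\mathcal R$ has domain $D$, has kept range, and fixes $J$ pointwise.

We use downward induction on $|J|$. If $D$ is kept, take the identity. Otherwise $J\subseteq S$. Let $C=C_0,\dots,C_m=D$ be the path in a clique tree. Each separator $J_i=C_{i-1}\cap C_i$ contains $J$. It also meets $\Sigma$, since $\Sigma$ is connected and meets both $C$ and $D$. So $|J_i|>|J|$.

Put $f_0=f$. Suppose $f_{i-1}\in\mathcal R$ has domain $C_{i-1}$, has kept range, and fixes $J$. By (B2), some $g\in\mathcal R$ with domain $C_i$ agrees with $f_{i-1}$ on $J_i$. The range of $g$ contains the kept separator $f_{i-1}(J_i)$, which is larger than $J$. By the induction hypothesis, some member of $\mathcal R$ fixes this separator pointwise and takes the range of $g$ to a kept clique. Compose it with $g$ to obtain $f_i$. Then $f_m$ proves the claim.

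The members of $\mathcal R$ with kept range form a bisimulation from $\Delta$ to $\Delta_1$. Indeed, (B1) and (B3) are inherited from $\mathcal R$, and the claim supplies (B2). ∎

**Lemma 6.2.** *Two bisimilar finite chordal graphs that admit no pruning are isomorphic.*

*Proof.* Use the notation of Section 2. We show by downward induction on $k$ that every member of $\mathcal R$ extends to a matching between $k$-blocks. This is trivial for large $k$, and the case $k=0$ proves the lemma. By Lemma 2.2, it suffices to check (E) for the set of all matchings between $(k+1)$-blocks.

Let $S$ be a separator of size $k$. Suppose two distinct $(k+1)$-blocks containing $S$ have the same type. A matching between them restricts to some $f\colon C\to C'$ in $\mathcal R$ that fixes $S$ pointwise. By Lemma 2.1, $C\setminus S$ and $C'\setminus S$ lie in different components of the complement of $S$. As no pruning is possible, $\operatorname{lk}S$ has exactly two components.

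So at each separator, either there are at least two types and each occurs once, or there is one type and it occurs twice. By Lemma 2.3, the same types occur at $S$ and at $\varphi_0(S)$, and they therefore have the same multiplicities. Choose a type-preserving bijection sending $B_0$ to $B_0'$. The definition of type supplies the matchings required by (E). ∎

## 7. Proofs of the main results

*Proof of Theorem A.* Assume (1). By Proposition 5.3, $\Lambda$ is chordal. By Corollary 4.3, $A_{\Gamma^+}$ and $A_{\Lambda^+}$ are quasi-isometric. Proposition 5.5 then gives (2).

Corollary 4.3 shows that (2) implies both (1) and (3). Condition (3) implies (2), because a finite chordal graph is bisimilar to its extension graph by Proposition 3.1.

By Lemma 6.1, every choice of $\Gamma^\flat$ is bisimilar to $\Gamma^+$. Lemma 6.2 then shows that $\Gamma^\flat$ is well defined up to isomorphism, and that (2) is equivalent to (4).

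For the algorithm, chordality can be tested and clique trees computed in polynomial time. Answer no if $\Lambda$ is not chordal or its largest clique does not have size $d$. Otherwise, let $n$ bound the numbers of vertices of $\Gamma$ and $\Lambda$. Each of $\Gamma^+$ and $\Lambda^+$ has at most $2n$ maximal cliques, all of size at most $d$. List the bijections between them that satisfy (B1); there are at most $4n^2d!$. Repeatedly delete any member for which (B2) or (B3) fails in the current list. No member of a bisimulation is ever deleted, and the final list is a bisimulation if it is nonempty. This decides (2).

Applied to a graph and itself, the same procedure finds all possible prunings, so it also computes $\Gamma^\flat$. ∎

*Proof of Corollary B.* By Theorem A, $\Lambda$ is chordal and is an induced subgraph of $(\Lambda^+)^e\cong(\Gamma^+)^e$. By symmetry, it suffices to embed $(\Gamma^+)^e$ in $\Gamma^e$ as an induced subgraph.

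We first embed $\Gamma^+$. View the clique tree $T_0$ of $\Gamma$ inside the clique tree $T$ of $\Gamma^e$. For each separator $S$, take an edge $CD$ of $T_0$ with $C\cap D=S$, and translate it by a generator in $C\setminus S$. The result is an edge $e$ leaving $T_0$ with $S_e=S$. Let $u$ be its outer endpoint, and choose $z_S\in C_u\setminus S$. This vertex occurs only beyond $e$, and different separators give different edges. So the $z_S$ are distinct and pairwise nonadjacent, and the neighbours of $z_S$ in $\Gamma$ are exactly the vertices of $S$. Thus $\Gamma^+$ is an induced subgraph of $\Gamma^e$.

Kim and Koberda [KK] proved that for a finite induced subgraph $\Theta$ of $\Gamma^e$, the map $v\mapsto v^N$ embeds $A_\Theta$ in $A_\Gamma$ for large $N$. Apply this to $\Theta=\Gamma^+$. Each vertex of $(\Gamma^+)^e$ is sent to the $N$-th power of a vertex of $\Gamma^e$. Roots in RAAGs are unique, so two elements commute exactly when their $N$-th powers do. Taking roots therefore gives the required induced embedding. The statement about groups follows from the same theorem of Kim and Koberda. ∎
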